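\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryD}{Corollary D}
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\va}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Efimov's theorem for ends and Milnor's conjecture]{The sharp decay in Efimov's theorem for ends, and a counterexample to Milnor's conjecture}
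\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a positive nonincreasing function. We prove that every complete surface in $\R^3$ with compact boundary and Gaussian curvature $K\le -k(r)$, where $r$ is the intrinsic distance to a point, has finite total curvature if and only if $\int_0^\infty s\,k(s)\,ds=+\infty$. The same condition is necessary and sufficient for the nonexistence of such surfaces without boundary. In contrast, no decay in terms of the mean curvature $H$ is allowed: if $\psi$ decreases to zero, however slowly, every surface with $K<0$ is a $C^1$ limit of surfaces with $K<-\psi(|H|)$. In particular there is an entire analytic graph with $K<0$ whose second fundamental form is bounded away from zero. This disproves a conjecture of J. Milnor.
\end{abstract}

\maketitle

Hilbert (\cite{hi}) showed in 1901 that no complete surface in $\R^3$ has constant negative curvature. In 1964 Efimov (\cite{e1}, see also \cite{mi}) reached the same conclusion for $C^2$ surfaces under the inequality $K\le-\kappa<0$. In 2014 Mendon\c ca (\cite{me}) and, independently, G\'alvez, Mart\'\i nez and Teruel (\cite{gmt}) carried this over to ends: a complete surface with compact boundary and $K\le-\kappa<0$ has finite total curvature.

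Two ways of weakening the hypothesis $K\le-\kappa$ have been studied. The first is to let $K$ decay at infinity. In 1968 Efimov (\cite{e2}) treated complete surfaces with $K<0$ on which
$$\bigl||K(x)|^{-1/2}-|K(y)|^{-1/2}\bigr|\le C_1d(x,y)+C_2,$$
and in \cite{gmt} this condition is shown to give finite total curvature when the boundary is compact. It forces $K\le-c(1+r)^{-2}$, where $r$ is the distance to a fixed point. On the side of existence, in answer to a question of Yau, Hong (\cite{ho}) immersed a class of complete metrics whose curvature decays like $r^{-2-\de}$. Cao, Han, Huang and Wang (\cite{chhw}) extended this to curvatures comparable to $-k(r)$ with $\int^\infty s\,k(s)\,ds<+\infty$, under some conditions on their monotonicity and oscillation. Rates such as $1/(r^2\log r)$ are covered by none of these results. Our first theorem locates the threshold exactly.

\begin{theoremA}
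Let $k:[0,+\infty)\to(0,+\infty)$ be nonincreasing, and suppose that
\begin{equation}\label{div}
\int_0^\infty s\,k(s)\,ds=+\infty .
\end{equation}
Let $M$ be a connected surface with compact, possibly empty, boundary, and let $\va:M\to\R^3$ be a complete $C^2$ immersion with $K\le-k(r)$. Then $\int_M|K|<+\infty$ and $\p M\ne\emptyset$.

Conversely, if {\rm(\ref{div})} fails, there is a complete smooth immersion of $\R^2$ into $\R^3$ with $K\le-k(r)$ and $\int|K|=+\infty$.
\end{theoremA}

A constant $k$ gives Efimov's Theorem and the main theorem of \cite{me}. Applying Theorem A to each end of a surface, we obtain the following.

\begin{corollaryB}
Let $k$ be as in Theorem A and satisfy {\rm(\ref{div})}. Let $M$ be a noncompact connected surface without boundary, with a complete $C^2$ immersion into $\R^3$ such that $K\le-k(r)$ outside a compact set. Then $M$ has finite topology and $\int_MK=2\pi\chi(M)$. In particular $M$ is not a Hadamard surface.
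\end{corollaryB}

The second way is to let $K$ be small where one of the principal curvatures $\kappa_1,\kappa_2$ is large. Here the expected statement was the following conjecture of J. Milnor (\cite{ko}, \cite{mi}), which the survey \cite{al} describes as the best known open problem related to Efimov's Theorem.

\medskip
\noindent{\bf Milnor's conjecture.} {\it If a complete surface in $\R^3$ has no umbilics and $\kappa_1^2+\kappa_2^2$ is bounded away from zero, then either $K$ changes sign or $K\equiv0$.}
\medskip

For $K\le0$ this was proved in \cite{gmt} when one fixed principal curvature is bounded away from zero. We show that it fails in general, and that the constant in Efimov's Theorem cannot be replaced by any function of the mean curvature $H$ tending to zero at infinity.

\begin{theoremC}
Let $\psi:[0,+\infty)\to(0,+\infty)$ be nonincreasing with limit $0$. Any smooth immersion with $K<0$ of a surface without boundary into $\R^3$ can be approximated, in the fine $C^1$ topology, by smooth immersions with $K<-\psi(|H|)$.
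\end{theoremC}

\begin{corollaryD}
There is a real analytic function $\R^2\to\R$ whose graph satisfies $K<0$ and $\kappa_1^2+\kappa_2^2>1$ at every point. Hence Milnor's conjecture is false.
\end{corollaryD}

\begin{remark}
Apply Theorem C to the catenoid and pass to the universal cover. We get a complete surface with $K<-\psi(|H|)$ and infinite total curvature. Thus, for a positive nonincreasing $\psi$, the condition $K\le-\psi(|H|)$ yields the conclusions of Theorem A exactly when $\inf\psi>0$. Our results say nothing about the case $K\ge0$ of Milnor's conjecture, for which see \cite{gk}.
\end{remark}

\begin{remark}
The plan of the proof of Theorem A is Efimov's: one excludes concave boundary points of the spherical image, with the help of short cross-cuts and of curves on which one coordinate varies slowly. Lemmas \ref{triangle} and \ref{area} are variants of arguments in \cite{mi}, \cite{me} and \cite{gmt}. The new part is the estimate in Lemma \ref{main}. We do not use Efimov's Theorem or his main lemma.

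The proof of Theorem C adds rapid corrugations one after another, as in Nash's work \cite{na}. The shape of our corrugations was suggested in part by the doubly periodic function with nowhere vanishing trace-free Hessian in the counterexample of Alp\"oge and Smith to the Carath\'eodory conjecture (see \cite{au}).
\end{remark}

\section{\bf Notations}

For an immersion $\va:M\to\R^3$ we denote by $\al$ the induced metric, by $N$ a unit normal and by $S$ the shape operator, so that $K=\det S$ and $H=\frac12\tr S$. The immersion is complete if $(M,d_\al)$ is a complete metric space. We set $r=d_\al(o,\cdot)$ for a fixed $o\in M$. The round metric of $S^2$ is $\nu$. If $K<0$, then $\be=N^*\nu$ is a Riemannian metric, and its area is
\begin{equation}\label{total}
A_\be(M)=\int_M|K|\,dA_\al .
\end{equation}
A {\it central chart} is the projection of an open hemisphere, from the center of $S^2$, onto the plane tangent at its pole. It takes geodesics to straight lines. The fine topologies are the strong Whitney topologies of \cite[Chapter 2]{hir}. The letter $C$ stands for positive constants which may change from line to line.

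\section{\bf An idea of the proofs}

Suppose that the spherical image has a concave boundary point $q$. The part of $M$ at distance greater than $R$ determines a small region near $q$, and we measure it by a bounded nonincreasing function $\Psi(R)$, built from its area and its support function. We show that $\Psi$ drops by at least a multiple of $R^2k(2R+1)$ between $R$ and $2R$. This is incompatible with (\ref{div}). Once concave points are excluded, $(M,\be)$ has finite area, and Theorem A follows from (\ref{total}).

For Theorem C we use inequalities $-K>f(t,H)$, which are very weak for large $t$ and give the desired one for $t=0$. Where $f$ is concave in $H$, two crossing families of corrugations of small amplitude $a$ increase $-K-f(t,H)$ by a multiple of $a^2$ at {\it every} point. We take for $f$ essentially a solution of the heat equation. Then decreasing $t$ strengthens the inequality only where $f$ is concave, and we reach $t=0$ in a locally finite number of steps.

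\section{\bf Some basic facts}

The first lemma expresses the familiar fact that a taut string minimizes the variation of every linear function. It is proved in the Appendix.

\begin{lemma}\label{string}
Let $\Omega$ be a simply connected surface with piecewise smooth boundary, and let $p:\Omega\to\R^2$ be a smooth immersion such that the length distance $d_*$ of the metric $|dp|^2$ is complete. For a unit vector $e$, let $\de_e(y,y')$ be the infimum of $\int|d\langle p,e\rangle|$ over the Lipschitz paths from $y$ to $y'$. If $e_1,e_2$ make an angle $\theta$, then
$$d_*(y,y')\sin\theta\le\de_{e_1}(y,y')+\de_{e_2}(y,y').$$
\end{lemma}

The second lemma provides the inequalities used for Theorem C.

\begin{lemma}\label{family}
For $\psi$ as in Theorem C there is a smooth positive function $f(t,h)$ on $[0,+\infty)\times\R$, even in $h$, such that:
\begin{enumerate}
\item[(a)] $f(0,h)\ge\psi(|h|)$, and $\sup_hf(t,h)\to0$ as $t\to+\infty$;
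\item[(b)] $f_t$ is bounded, and $f-hf_h-\frac14f_h^2>0$;
\item[(c)] for each $t_0$, the set $Z=\{(t,h)\mid 0\le t\le t_0,\ f_t(t,h)\le0\}$ is compact, and $f_{hh}<0$ on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $c=2e\psi(0)$ and $c_j=2^{-j}c$ for $j\ge1$. Choose $\si_j$ increasing to $+\infty$ with $\si_1\ge\max\{1,\sqrt{2c}\}$ and $\psi(\si_j)\le2^{-j}\psi(0)$. With $v_j=\si_j^2+t$, define
$$u_j=c_j\si_jv_j^{-1/2}e^{-h^2/v_j},\qquad u=\sum_ju_j,\qquad m(t)=2-\frac1{1+t},\qquad f=mu .$$
The series and all its derivatives converge uniformly and are bounded, and $u_t=\frac14u_{hh}$. In particular $f_t$ is bounded.

If $j$ is the least index with $|h|\le\si_j$, then $f(0,h)\ge c_j/e=2^{1-j}\psi(0)\ge\psi(|h|)$. The rest of (a) follows by dominated convergence. By the Cauchy--Schwarz inequality,
$$u_h^2\le u\sum_j\frac{4h^2}{v_j^2}u_j\le u\sum_j\frac{4c_j}{e\,v_j}\le\frac{2u}e .$$
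Thus $\frac14f_h^2\le f/e$. Since $hf_h\le0$, we get (b).

We have $f_t=m'u+\frac14mu_{hh}$, so $u_{hh}\le-2u/(1+t_0)^2<0$ on $Z$. Fix $J$ with $\si_J>1+t_0$. For $j\ge J$ we have $(u_j)_{hh}\ge-2u_j/\si_J^2$. The finitely many other terms are convex in $h$ for large $|h|$, uniformly in $t\le t_0$. Hence $u_{hh}>-2u/(1+t_0)^2$ for large $|h|$, and (c) follows.
\end{proof}

\section{\bf Proof of Theorem A}

Let $\va$ be as in the first part of Theorem A. Passing to a covering does not decrease $r$, so it preserves the inequality $K\le-k(r)$. Thus we may suppose that $M$ is orientable.

We may also suppose that $\va$ is smooth. Indeed, $M$ has a compatible smooth structure, and smooth maps are dense in the fine $C^2$ topology (\cite[Chapter 2]{hir}). So there is a smooth immersion with $\frac14\al\le\al'\le4\al$ and $K'\le K/2$. It is complete, it satisfies $K'\le-\frac12k(2r')$, and $|K|\,dA_\al\le8|K'|\,dA_{\al'}$. The function $\frac12k(2s)$ still satisfies (\ref{div}).

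The following is a version of Efimov's notion of concave point.

\begin{definition}\label{concave}
We say that $N$ has a concave point if there are a central chart $x$, a closed round disc $E$ in its plane, a point $q\in\p E$, a number $\ep>0$ and a continuous map
$$\si:\Omega=\{|x-q|\le\ep\}-\bigl(\operatorname{int}E\cup\{q\}\bigr)\longrightarrow M-\p M,$$
such that $x\circ N\circ\si$ is the identity and $\si(x)$ leaves every compact subset of $M$ as $x\to q$.
\end{definition}

\begin{lemma}\label{main}
Under the hypotheses of Theorem A, $N$ has no concave point.
\end{lemma}

\begin{proof}
Suppose that it has one. We identify $\Omega$ with $\si(\Omega)$, take the pole of the chart to be vertical, and let $p:\Omega\to\R^2$ be the horizontal projection of $\va$. Locally the surface is the graph of a function $F(p)$, with $x=-\nabla F$ and $\det\Hess F=(1+|x|^2)^2K$. Hence the matrix $Dp=\p p/\p x$ is symmetric, and
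$$\det Dp=-g^2,\qquad 0<g^2\le C/|K|,\qquad |dp|\le|d\va|\le C|dp| .$$
These properties survive a translation and a dilation of $x$, and a simultaneous rotation of $x$ and $p$. So we may assume that $E$ is the unit disc, $q=(1,0)$ and $\ep\le\frac1{10}$.

Smoothing $r$, we get a smooth function $\rho$ on $\Omega$ with $|\rho-r|\le1$ and $|d\rho|\le C|dp|$. By completeness $\rho\to+\infty$ at $q$. Thus the distance $d_*$ of $|dp|^2$ on $\Omega$ is complete. The area element of $|dp|^2$ is $g^2dx_1dx_2$, and
\begin{equation}\label{gbound}
g^2\le C/k(\rho+1).
\end{equation}

Let $\Gamma=\Omega\cap\{|x-q|=\ep\}$, and fix $R_0>\max\{1,\max_\Gamma\rho\}$. For $R\ge R_0$, let $O_R$ be the component of $\{\rho<R\}$ containing $\Gamma$. Let $D_R$ be the component of $\Omega-O_R$ containing the points close to $q$. The sets $O_R$ increase with $R$, and the sets $D_R$ decrease.

Call $R$ regular if it is a regular value of $\rho$ and of $\rho|_{\p\Omega}$. Almost every $R$ is regular. For such $R$ the frontier of $O_R$ in $\Omega$ consists of finitely many disjoint smooth curves in $\{\rho=R\}$. Each of them separates $\Omega$, since $\Omega$ is simply connected. Hence each component of $\Omega-O_R$ has exactly one of these curves as its frontier. We denote the frontier of $D_R$ by $\Sigma_R$.

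For $\theta\in(-\pi,\pi]$ set $n_\theta=(\cos\theta,\sin\theta)$, and define
$$h_R(\theta)=\sup_{x\in D_R}\langle x,n_\theta\rangle,\qquad I_R=\{\theta\mid h_R(\theta)>1\},\qquad P(R)=\int_{I_R}(h_R-1)\,d\theta .$$
Note that $I_R\subset(-\frac\pi4,\frac\pi4)$, and that the supremum is attained for $\theta\in I_R$. Let $\om(R)$ be the measure of $I_R$, and $A(R)$ the Euclidean area of $D_R$ in the $x$-plane. Both $A$ and $P$ are positive and nonincreasing. Set
$$\Phi=A+P,\qquad\Psi=\Phi^{2/3}.$$

\begin{claim}\label{cube}
$\Phi(R)\le\om(R)^3$.
\end{claim}

Indeed, let $1+m$ be the maximum of $|x|$ on $D_R$, so that $0<m\le\frac1{10}$. Then $I_R$ contains an interval of length $2\theta_0$, where $\sec\theta_0=1+m$. Thus $m\le\theta_0^2\le\om^2/4$. Every point of $D_R-E$ has its polar angle in $I_R$, so $A\le2\om m$. Also $P\le\om m$. Claim \ref{cube} follows.

\begin{claim}\label{drop}
There is a constant $C$ such that, if $R_0\le a<b$ and $\Phi(b)\ge\frac12\Phi(a)$, then
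\begin{equation}\label{dropineq}
(b-a)^2\,k(b+1)\le C\bigl(\Psi(a)-\Psi(b)\bigr).
\end{equation}
\end{claim}

Set $L=b-a$, $G=k(b+1)^{-1/2}$ and $\Delta=\Phi(a)-\Phi(b)$. By (\ref{gbound}) we have $g\le CG$ on $O_b$.

We first find two short cross-cuts. Let $\ell(R)$ be the $|dp|$-length of $\{\rho=R\}\cap O_b\cap D_a$. Since $O_b\cap D_a\subset D_a-D_b$, the coarea formula gives
$$\int_a^b\ell(R)\,dR\le C\int_{O_b\cap D_a}g^2\,dx_1dx_2\le CG^2\Delta .$$
So there are regular values $a'\in(a,a+\frac L3)$ and $b'\in(b-\frac L3,b)$ with
\begin{equation}\label{short}
\ell(a')+\ell(b')\le CG^2\Delta/L .
\end{equation}
The curves $\Sigma_{a'}$ and $\Sigma_{b'}$ have lengths at most $\ell(a')$ and $\ell(b')$. Fix $y'\in\Sigma_{a'}$ and $y\in\Sigma_{b'}$.

Next we choose two directions. Write $\om=\om(b')$. We have
$$\int_{I_{b'}}(h_{a'}-h_{b'})\,d\theta\le P(a')-P(b')\le\Delta .$$
Thus $h_{a'}-h_{b'}\le2\Delta/\om$ on a subset of $I_{b'}$ of measure at least $\om/2$. Take $\theta_1,\theta_2$ in this subset with $|\theta_1-\theta_2|\ge\om/3$. Then $\sin|\theta_1-\theta_2|\ge\om/5$.

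Fix $i\in\{1,2\}$, write $n=n_{\theta_i}$, and let $e=e_i$ be a unit vector orthogonal to $n$. We assert that there is a smooth vector field $V$ on $\Omega$ with
\begin{equation}\label{field}
\langle V,n\rangle=1,\qquad|\langle Dp\,V,e\rangle|<2g .
\end{equation}
At a point where $\langle Dp\,e,e\rangle\ne0$, some vector $V=n+se$ has $\langle Dp\,V,e\rangle=0$. At a point where $\langle Dp\,e,e\rangle=0$, the symmetry of $Dp$ gives $|\langle Dp\,n,e\rangle|=g$, and we take $V=n$. These choices satisfy (\ref{field}) at nearby points too. The conditions are convex in $V$, so a partition of unity gives the field.

Let $c$ be the integral curve of $V$ starting at a point of $D_{b'}$ where $\langle x,n\rangle=h_{b'}(\theta_i)>1$. Then $\langle c(t),n\rangle=h_{b'}(\theta_i)+t$. Hence $c$ stays away from $E$, and $c(t)\notin D_{b'}$ for $t>0$. In particular $c(0)\in\Sigma_{b'}$. As $D_{a'}$ does not meet $\Gamma$, the curve can be continued while it is in $D_{a'}$. So it reaches $\Sigma_{a'}\subset O_{b'}$ at a first time
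$$T\le h_{a'}(\theta_i)-h_{b'}(\theta_i)\le2\Delta/\om .$$

While $c$ is in the closure of $O_{b'}$, the derivative of $\langle p\circ c,e\rangle$ is at most $CG$ in absolute value. Before time $T$ the curve may also visit components of $\Omega-O_{b'}$ other than $D_{b'}$. Such a component lies in $D_{a'}$, and $c$ enters and leaves it through the same frontier curve. Taking these components in turn, we replace the part of $c$ between its first and last visits by an arc of that frontier curve. The inserted arcs have total length at most $\ell(b')$. Finally we join the endpoints to $y$ and $y'$ along $\Sigma_{b'}$ and $\Sigma_{a'}$. This shows that
$$\de_{e_i}(y,y')\le CG\Delta/\om+2\ell(b')+\ell(a'),\qquad i=1,2 .$$

By Lemma \ref{string} and (\ref{short}),
$$\frac L3\le\rho(y)-\rho(y')\le Cd_*(y,y')\le\frac C\om\Bigl(\frac{G\Delta}\om+\frac{G^2\Delta}L\Bigr).$$
For $\tau=L/G$ this reads $\tau^2\le C(\tau\Delta/\om^2+\Delta/\om)$, whence $\tau^2\le C(\Delta^2/\om^4+\Delta/\om)$. Claim \ref{cube} gives $\om^3\ge\Phi(b')\ge\frac12\Phi(a)\ge\Delta$. Therefore
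$$\tau^2\le C\Delta/\om\le C\Delta\,\Phi(a)^{-1/3}\le C\bigl(\Psi(a)-\Psi(b)\bigr),$$
and Claim \ref{drop} is proved.

\begin{claim}\label{alldrop}
Inequality {\rm(\ref{dropineq})} holds, with a larger constant, for all $R_0\le a<b$.
\end{claim}

We may suppose that $\Phi(b)<\frac12\Phi(a)$. Then $\Psi(a)\le3(\Psi(a)-\Psi(b))$. The intervals
$$J_j=\{R\in[a,b]\mid2^{-j-1}\Phi(a)<\Phi(R)\le2^{-j}\Phi(a)\},\qquad j\ge0,$$
cover $[a,b]$. Claim \ref{drop} applies to any two points of $J_j$, so the length of $J_j$ is at most $C2^{-j/3}\bigl(\Psi(a)/k(b+1)\bigr)^{1/2}$. Summing over $j$ proves Claim \ref{alldrop}.

Now take $a=2^jR_0$ and $b=2a$, and add the inequalities. We get
$$\sum_{j\ge0}4^j\,k(2^{j+1}R_0+1)\le C\,\Psi(R_0)<+\infty .$$
Since $k$ is nonincreasing, this contradicts (\ref{div}). Lemma \ref{main} is proved.
\end{proof}

In the next two lemmas, lengths, geodesics and balls refer to $\be$. We write $D(y)=d_\be(y,\p M)$, with $D\equiv+\infty$ if $\p M=\emptyset$.

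\begin{lemma}\label{triangle}
Suppose that $N$ has no concave point. If $d_\be(y,y')<\min\{\pi,\frac12D(y)\}$, then $y$ and $y'$ are joined by a geodesic of length less than $\pi$, and $d_\be(y,y')=d_\nu(N(y),N(y'))$.
\end{lemma}

\begin{proof}
We first shorten a single corner.

\begin{claim}\label{corner}
If two geodesics from $b$ to $a$ and from $b$ to $c$ have total length $\ell<\min\{\pi,D(b)\}$, then $a$ and $c$ are joined by a geodesic of length at most $\ell$.
\end{claim}

This is clear if their images under $N$ lie on one great circle. Otherwise, prolong both geodesics slightly beyond $a$ and $c$, so that their total length $\ell'$ is still less than $\min\{\pi,D(b)\}$. Their images lie in an open hemisphere. In its central chart they are two sides of a triangle $T$, all of whose points are within spherical distance $\ell'$ of $N(b)$.

Let $W$ be the set of points $z$ of the chart such that the segment from $N(b)$ to $z$ lifts to a path in $M-\p M$ starting at $b$. Let $\si(z)$ be the endpoint of the lift. Then $W$ is open, it contains the two sides, and $\si$ is a continuous section of $N$ over $W$. Let $t_a,t_b,t_c$ be the barycentric coordinates of $T$, where $t_b=1$ at $N(b)$, and set
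$$T_\la=\{z\in T\mid t_b^2\ge\la t_at_c\},\qquad\la>0 .$$
These compact sets shrink to the two sides as $\la\to+\infty$. So $\la_0=\inf\{\la\mid T_\la\subset W\}$ is finite.

Suppose that $\la_0>0$. The set $T'=T\cap\{t_b^2>\la_0t_at_c\}$ lies in $W$. Since $W$ is open, $T_{\la_0}$ does not. Take $q\in T_{\la_0}-W$. It is an interior point of $T$ on the nondegenerate conic $t_b^2=\la_0t_at_c$, and near $q$ the complement of $T'$ is the convex side of this conic. Hence, for a large disc $E$ tangent to the conic at $q$ and a small $\ep$, the set $\Omega$ of Definition \ref{concave} lies in $T'$.

As $N$ has no concave point, there are $z_j\to q$ in $\Omega$ such that $\si(z_j)$ converges to some $m\in M$. We have $m\notin\p M$, because $d_\be(b,m)\le\ell'$. The local inverse of $N$ which sends $q$ to $m$ agrees with $\si$ at $z_j$ for large $j$. By connectedness it agrees with $\si$ at all points of $T'$ near $q$. The half-open segment $[N(b),q)$ lies in $T'$, so we conclude that $q\in W$, a contradiction.

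Thus $\la_0=0$, and $W$ contains $T\cap\{t_b>0\}$. This set contains the segment from $N(a)$ to $N(c)$, and its image under $\si$ is the required geodesic. Claim \ref{corner} is proved.

Now join $y$ to $y'$ by a broken geodesic of length $\ell<\min\{\pi,\frac12D(y)\}$. Each of its vertices has $D>\ell$, so Claim \ref{corner} removes them one at a time. We obtain a geodesic of length less than $\pi$. Its image is minimizing in $S^2$. Since $N$ does not increase distances, Lemma \ref{triangle} follows.
\end{proof}

\begin{lemma}\label{area}
If $N$ has no concave point, then $A_\be(M)<+\infty$.
\end{lemma}

\begin{proof}
Suppose first that $D(y)>2\pi$ for some $y$, and let $B$ be the open ball of radius $\pi$ about $y$. By Lemma \ref{triangle}, every point of $B$ is reached from $y$ by a geodesic of length less than $\pi$, so $N$ is injective on $B$. Moreover $d_\be(y,\cdot)=d_\nu(N(y),N(\cdot))$ on $B$, and hence on $\bar B$.

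Let $z\in\bar B-B$. Then $z\notin\p M$ and $N(z)=-N(y)$. Take a small punctured disc $U$ about $z$ on which $N\ne-N(y)$. The set $U\cap B=U\cap\bar B$ is nonempty, open and closed in $U$, so $U\subset B$. Thus $\bar B$ is open, $M=\bar B$, and $M-B$ is discrete. It follows that $\p M=\emptyset$ and $A_\be(M)\le4\pi$.

It remains to treat the case in which $D\le2\pi$ on $M$. Choose $0<\ep<1$ so that $\{D\le\ep\}$ is compact, and set $\eta=\ep/8$. By Lemma \ref{triangle}, $N$ preserves distances on any ball of radius $\eta$ centered in $\{D\ge\ep\}$. So such a ball is totally bounded and has area at most $4\pi$.

Set $M_j=\{\ep\le D\le\ep+j\eta/2\}$. The set $M_0$ is compact. If $M_j$ is totally bounded, cover it by finitely many balls of radius $\eta/4$ centered in $M_j$. The concentric balls of radius $\eta$ cover $M_{j+1}$, which is therefore totally bounded and of finite area. For large $j$ we have $M=\{D\le\ep\}\cup M_j$. Lemma \ref{area} is proved.
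\end{proof}

\begin{proof}[\bf Proof of Theorem A]
By Lemmas \ref{main} and \ref{area} and equation (\ref{total}), $\int_M|K|<+\infty$. If $\p M$ were empty, the same would hold for the universal cover of $M$. This cover is a Hadamard surface, so its circles of radius $s$ have length at least $2\pi s$. Its total absolute curvature is then at least $2\pi\int_0^\infty s\,k(s)\,ds=+\infty$, a contradiction.

Now suppose that (\ref{div}) fails. Mollifying $k(\max\{|s|-1,0\})$, we get a smooth even function $\tilde k(s)\ge k(|s|)$ with $\int_0^\infty(1+s)\tilde k\,ds<+\infty$. Let $u$ solve $u''=\tilde ku$, $u(0)=c>0$, $u'(0)=0$. Then $u$ is even and convex, and $u\ge c$. For $s\ge0$ we have $u''\le\tilde k\,(c+su')$, so Gronwall's inequality gives
$$|u'|\le c\Bigl(\int_0^\infty\tilde k\,ds\Bigr)\exp\int_0^\infty s\,\tilde k\,ds .$$
Choose $c$ so that the right side is less than $1$. The map
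$$(s,\theta)\in\R^2\longmapsto\Bigl(u(s)\cos\theta,\ u(s)\sin\theta,\ \int_0^s\sqrt{1-u'^2}\Bigr)$$
is an immersion with the complete metric $ds^2+u^2d\theta^2$. With $o=(0,0)$ we have $r\ge|s|$, so $K=-\tilde k(s)\le-k(r)$. The total curvature is infinite, by the invariance under translations in $\theta$.
\end{proof}

\begin{proof}[\bf Proof of Corollary B]
We may assume that $M$ is orientable. Suppose first that the immersion is smooth. Remove from $M$ the interior of a large compact smooth domain. Finitely many components remain, and each satisfies the hypotheses of Theorem A with $k(s+c)$ in place of $k(s)$, for some constant $c$. Hence $\int_M|K|<+\infty$.

A complete open surface with integrable curvature has finite topology (Huber, \cite{hu}). By the theorem of Fiala, Hartman and Shiohama (\cite[Chapter 5]{sst}), it also satisfies
$$\lim_{s\to\infty}\frac{2A_\al(\{r\le s\})}{s^2}=2\pi\chi(M)-\int_MK .$$
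If this limit were positive, the set $\{2^j<r\le2^{j+1}\}$ would have area at least $4^j/C$ for large $j$. Then (\ref{div}) would give $\int_M|K|=+\infty$. So the limit is zero.

A $C^2$ immersion can be smoothed as at the beginning of this section, with $K'\le K/2$ outside a compact set and with an arbitrarily small $L^1$ change in $K\,dA_\al$. So the formula holds for it too. Finally, a Hadamard surface has $\int_MK\le0<2\pi\chi(M)$.
\end{proof}

\section{\bf Proof of Theorem C}

Fix $f$ as in Lemma \ref{family}. For a symmetric $2\times2$ matrix $S$ set
$$F_t(S)=-\det S-f\bigl(t,\tfrac12\tr S\bigr).$$
We apply $F_t$ to shape operators, using orthonormal frames and identifying symmetric endomorphisms with bilinear forms. As $f$ is even in $h$, the sign of the normal does not matter. Taylor's formula gives
\begin{equation}\label{taylor}
F_t(S+E)=F_t(S)+L(E)-\det E+\mu(\tr E)^2+O(|E|^3).
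\end{equation}
Here $\mu=-\frac18f_{hh}$, and $-L$ is the differential of the determinant at $T=S+\frac12f_h\mathrm{Id}$. The derivatives of $f$ are taken at $(t,h)$ with $h=\frac12\tr S$.

The quadratic form $\xi\mapsto L(\xi\otimes\xi)$ has the same determinant as $T$. If $F_t(S)\ge0$, Lemma \ref{family}(b) gives
$$\det T=\det S+hf_h+\tfrac14f_h^2\le-f+hf_h+\tfrac14f_h^2<0 .$$
So there are two independent unit covectors $n_1,n_2$ and a number $B\ne0$ such that
\begin{equation}\label{null}
L\bigl((pn_1+qn_2)\otimes(pn_1+qn_2)\bigr)=pqB\qquad\text{for all }p,q\in\R .
\end{equation}

\begin{lemma}\label{step}
Let $\mathcal K$ be a compact set of pairs $(t,S)$, invariant under orthogonal conjugation, on which $F_t(S)\ge0$ and $\mu>0$. There are $a_0,c_0,C_0>0$ with the following property.

Let $\va$ be a smooth immersion of an open disc $U\subset\R^2$, and let $t\ge0$ be a smooth function on $U$ with $F_t(S)>0$. Let $a:U\to[0,a_0]$ be smooth with compact support, and suppose that $(t,S)\in\mathcal K$ on $\supp a$. Then for each $\eta>0$ there is a smooth immersion $\va'$, equal to $\va$ outside $\supp a$ and $\eta$-close to $\va$ in $C^1$, with
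$$|H'-H|\le C_0a+\eta,\qquad F_t(S')\ge F_t(S)+c_0a^2-\eta .$$
\end{lemma}

\begin{proof}
Since $U$ is simply connected, we may choose $n_1,n_2$ smoothly on $U$. Then $B$, $\mu$ and $\la=\det(n_1\otimes n_1+n_2\otimes n_2)\in(0,1]$ are smooth functions. On $\supp a$ the functions $\mu$ and $|B|$ lie between positive constants which depend only on $\mathcal K$.

We use two small parameters, first $\de$ and then $\ep$. The constants $C$, and those in $O(\de)$ and $O(a^3)$, depend only on $\mathcal K$. The constants in $O(\ep)$ and $O(\ep^2)$ may depend on everything chosen before $\ep$.

Cover $\supp a$ by finitely many small open squares $Q\subset U$, obtained by slightly enlarging the squares of a fine grid. Give them labels $j_Q\in\{1,2,3,4\}$ so that distinct squares with the same label are disjoint. Choose smooth functions $\chi_Q$ with compact support in $Q$, values in $[0,1]$, and $\sum\chi_Q^2=1$ on $\supp a$. If the grid is fine enough, there are linear functions $\xi_{1,Q},\xi_{2,Q}$ with $|d\xi_{i,Q}-n_i|<\de$ on $Q$. Set
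$$y_i=\sum_Q\chi_Q\cos\frac{j_Q\,\xi_{i,Q}}\ep,\qquad z_i=y_i^2-\frac12\qquad(i=1,2).$$

Expand $y_i^2$ by the product formula for cosines. On $\supp a$ the constant terms add up to $\frac12$. Each of the other terms has a phase $\Theta/\ep$ with $d\Theta=pn_i+O(\de)$, where $p=2j_Q$, or $p=j_Q\pm j_{Q'}$ for two distinct overlapping squares. In all cases $1\le|p|\le8$. Therefore, on $\supp a$,
\begin{equation}\label{Y}
Y:=\mu z_1z_2-(2\mu-\la)y_1y_2=\sum_lA_l\cos\frac{\Theta_l}\ep .
\end{equation}
In this finite sum the $A_l$ are smooth, the $\Theta_l$ are linear, and neither depends on $\ep$. Moreover $\sum|A_l|\le C$ on $\supp a$, since each point lies in at most four squares. On $\supp A_l$ we have $d\Theta_l=p_ln_1+q_ln_2+O(\de)$, with integers $1\le|p_l|,|q_l|\le8$.

Define $\va'=\va+wN$, where
$$w=-\ep^2a\sum_{i,Q}\frac{\chi_Q}{j_Q^2}\cos\frac{j_Q\,\xi_{i,Q}}\ep-\ep^2a^2\sum_l\frac{A_l}{p_lq_lB}\cos\frac{\Theta_l}\ep .$$
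Then $w=O(\ep^2)$, $dw=O(\ep)$ and $\Hess w=E_1+E_2+O(\de)+O(\ep)$, where
\begin{align*}
E_1&=a\,(y_1\,n_1\otimes n_1+y_2\,n_2\otimes n_2),\\
E_2&=a^2\sum_l\frac{A_l\cos(\Theta_l/\ep)}{p_lq_lB}\,(p_ln_1+q_ln_2)\otimes(p_ln_1+q_ln_2).
\end{align*}
For small $\ep$ the map $\va'$ is an immersion. Its metric is $\al+O(\ep^2)$, and its second fundamental form exceeds that of $\va$ by $\Hess w+O(\ep)$. So its principal curvatures are the eigenvalues of $S+E_1+E_2$, up to $O(\de)+O(\ep)$.

We have $|E_1|\le Ca$ and $|E_2|\le Ca^2$. By (\ref{null}) and (\ref{Y}), $L(E_1)=0$ and $L(E_2)=a^2Y$. Also
$$-\det E_1+\mu(\tr E_1)^2=a^2\bigl(\mu(y_1^2+y_2^2)+(2\mu-\la)y_1y_2\bigr).$$
Thus (\ref{taylor}) gives
\begin{align*}
F_t(S+E_1+E_2)-F_t(S)&=\mu a^2\,(y_1^2+y_2^2+z_1z_2)+O(a^3)\\
&=\mu a^2\bigl(y_1^2+\tfrac12\bigr)\bigl(y_2^2+\tfrac12\bigr)+O(a^3).
\end{align*}
The last product of brackets is at least $\frac14$. Hence the difference is at least $c_0a^2$, where $c_0=\frac18\min_{\mathcal K}\mu$, provided that $a_0$ is small in terms of $\mathcal K$. Choosing $\de$ and then $\ep$ small enough completes the proof of Lemma \ref{step}.
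\end{proof}

It is essential that $a_0$, $c_0$ and $C_0$ do not depend on the derivatives of $S$. This allows us to fix the number of steps in advance.

\begin{lemma}\label{disc}
Let $\va:M\to\R^3$ be a smooth immersion, and let $t\ge0$ be a smooth function on $M$ with $F_t(S)>0$. Let $\chi:M\to[0,1]$ be smooth, with compact support in a coordinate disc $U$. Then there are smooth immersions $\va'$, equal to $\va$ outside $\supp\chi$ and arbitrarily $C^1$-close to $\va$, with $F_{(1-\chi^2)t}(S')>0$ on $M$.
\end{lemma}

\begin{proof}
Take $t_0>\max_{\supp\chi}t$, and let $Z$ be as in Lemma \ref{family}(c). Write $Z_s$ for the closed $s$-neighborhood of $Z$ in $[0,t_0]\times\R$, and fix $s>0$ with $f_{hh}<0$ on $Z_{2s}$. The set
$$\mathcal K=\bigl\{(t,S)\bigm|(t,\tfrac12\tr S)\in Z_{2s},\ 0\le F_t(S)\le2\bigr\}$$
is compact, because $|S|^2=(\tr S)^2-2\det S$. Let $a_0,c_0,C_0$ be given by Lemma \ref{step}, and set $\Lambda=\sup|f_t|$. Choose an integer $n$ so large that, with $a_1=(\Lambda t_0/(c_0n))^{1/2}$,
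$$a_1\le a_0,\qquad C_0a_1<s/4,\qquad t_0/n<s/4,\qquad\Lambda t_0/n<1/2 .$$

Set $\tau_j=(1-j\chi^2/n)\,t$ for $0\le j\le n$. Starting with $\va_0=\va$, we construct immersions $\va_j$ with $F_{\tau_j}(S_j)>0$. Suppose that $\va_j$ is given, and consider the compact set
$$X=\{x\in\supp\chi\mid(\tau_j,H_j)\in Z_s,\ F_{\tau_j}(S_j)\le1\}.$$
Choose a smooth $\zeta:U\to[0,1]$, equal to $1$ on $X$, such that $(\tau_j,S_j)\in\mathcal K$ on $\supp\zeta\cap\supp\chi$. Let $\va_{j+1}$ be given by Lemma \ref{step}, applied to $\va_j$ and $\tau_j$ with $a=a_1\zeta\chi$. We take $\eta$ smaller than $1/2$, than $s/4$ and than $\min_{\supp\chi}F_{\tau_j}(S_j)$.

Nothing changes outside $\supp\chi$. On $\supp\chi$ we have $0\le\tau_j-\tau_{j+1}\le t_0\chi^2/n$, and
$$F_{\tau_{j+1}}(S_{j+1})\ge F_{\tau_j}(S_j)-\eta+c_0a^2+\int_{\tau_{j+1}}^{\tau_j}f_t(\tau,H_{j+1})\,d\tau .$$
The integral is at least $-\Lambda t_0\chi^2/n$. There are three cases.
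\begin{enumerate}
\item At a point of $X$ we have $c_0a^2=\Lambda t_0\chi^2/n$, which compensates the integral.
\item Where $F_{\tau_j}(S_j)>1$, the right side exceeds $1-\frac12-\frac12=0$.
\item Where $(\tau_j,H_j)\notin Z_s$, the points $(\tau,H_{j+1})$ in the integral are outside $Z$, because $|H_{j+1}-H_j|<s/2$ and $|\tau-\tau_j|<s/4$. So the integral is nonnegative.
\end{enumerate}
In each case $F_{\tau_{j+1}}(S_{j+1})>0$. We take $\va'=\va_n$. Each of the $n$ steps is as small in $C^1$ as we please, so Lemma \ref{disc} is proved.
\end{proof}

\begin{proof}[\bf Proof of Theorem C]
Let $\va:M\to\R^3$ have $K<0$. Since $\sup_hf(t,h)\to0$, there is a smooth function $t\ge0$ on $M$ so large that $F_t(S)>0$. Choose functions $\chi_1,\chi_2,\dots$ as in Lemma \ref{disc}, with locally finite supports, such that the sets $\{\chi_i=1\}$ cover $M$.

Apply Lemma \ref{disc} with $\chi_1,\chi_2,\dots$ in turn, each time replacing $t$ by $(1-\chi_i^2)t$. On every compact set the immersions are eventually constant and the function $t$ is eventually zero. So the limit is a smooth immersion with $F_0(S)>0$, that is,
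$$-K>f(0,H)\ge\psi(|H|).$$
The $i$-th change has compact support and is arbitrarily small in $C^1$. Hence the limit can be kept in any given fine $C^1$ neighborhood of $\va$.
\end{proof}

\begin{proof}[\bf Proof of Corollary D]
Apply Theorem C to $\va(x,y)=(x,y,xy)$ with $\psi(h)=1/(1+h^2)$. Diffeomorphisms form an open set in the fine $C^1$ topology (\cite[Chapter 2]{hir}). So the horizontal projection of a close enough approximation is a diffeomorphism of $\R^2$, and we get an entire smooth graph with $K<-1/(1+H^2)$.

This inequality is open in the fine $C^2$ topology, in which real analytic functions on $\R^2$ are dense (Whitney, \cite{wh}). So the graph may be taken analytic. It is complete, as is any entire graph. It has no umbilics, since $K<0$. Finally,
$$\kappa_1^2+\kappa_2^2=4H^2-2K>4H^2+\frac2{1+H^2}\ge2 .\qedhere$$
\end{proof}

\section{\bf Appendix - Proof of Lemma \ref{string}}

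The length space $(\Omega,d_*)$ is complete and locally compact, so there is a shortest path $\gamma$ from $y$ to $y'$. We parametrize it by arc length. Every $v\in\R^2$ satisfies $|v|\sin\theta\le|\langle v,e_1\rangle|+|\langle v,e_2\rangle|$. Thus it suffices to show that $\gamma$ realizes $\de_e(y,y')$ for every unit vector $e$.

Set $u=\langle p,e\rangle$. The function $u\circ\gamma$ is Lipschitz. By the area formula and Sard's theorem, almost every $t\in\R$ has the following properties:
\begin{enumerate}
\item $u\circ\gamma$ takes the value $t$ finitely many times, always at interior parameters where it has a nonzero derivative;
\item $t$ is a regular value of $u|_{\p\Omega}$, and is not the value of $u$ at a corner.
\end{enumerate}
Fix such a $t$, and let $\la$ be a component of $u^{-1}(t)$ which meets $\gamma$. It is a properly embedded curve, transversal to $\p\Omega$. Since $\Omega$ is simply connected, $\la$ separates it into two sides.

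The map $p$ immerses $\la$ into a straight line, so $d_*(z,z')=|p(z)-p(z')|$ for $z,z'\in\la$. If $\gamma$ met $\la$ twice, the arc of $p\circ\gamma$ between the two meetings would be a segment of that line, contrary to (1). So $\gamma$ meets $\la$ exactly once, and by (1) it changes sides there. Hence $\la$ separates $y$ from $y'$.

It follows that any Lipschitz path $c$ from $y$ to $y'$ meets each of these components. Therefore $u\circ c$ takes the value $t$ at least as many times as $u\circ\gamma$ does. Integrating in $t$ gives $\int_\gamma|du|\le\int_c|du|$. Lemma \ref{string} is proved.

\begin{thebibliography}{CHHW}
\bibitem[Al]{al} Alexandrov, V., {\it Around Efimov's differential test for homeomorphism}, arXiv:2006.15322.
\bibitem[AU]{au} Ando, N., Umehara, M., {\it A simple construction of smooth counterexamples to the Loewner and Carath\'eodory conjectures}, arXiv:2610.34036.
\bibitem[CHHW]{chhw} Cao, W., Han, Q., Huang, F., Wang, D., {\it The isometric immersion of negatively curved surfaces with finite total curvature}, arXiv:2308.02832.
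\bibitem[Ef1]{e1} Efimov, N. V., {\it Generation of singularities on surfaces of negative curvature} (Russian), Mat. Sbornik {\bf 64} (1964), 286--320.
\bibitem[Ef2]{e2} Efimov, N. V., {\it Differential criteria for homeomorphism of certain mappings with applications to the theory of surfaces} (Russian), Mat. Sbornik {\bf 76} (1968), 499--512.
\bibitem[GMT]{gmt} G\'alvez, J. A., Mart\'\i nez, A., Teruel, J. L., {\it Complete surfaces with ends of non positive curvature}, Adv. Math. {\bf 281} (2015); arXiv:1405.0851.
\bibitem[GK]{gk} Guilfoyle, B., Klingenberg, W., {\it Proof of the Toponogov conjecture on complete surfaces}, arXiv:2002.12787.
\bibitem[Hi]{hi} Hilbert, D., {\it Ueber Fl\"achen von constanter Gaussscher Kr\"ummung}, Trans. Amer. Math. Soc. {\bf 2} (1901), 87--99.
\bibitem[Hir]{hir} Hirsch, M. W., {\it Differential Topology}, Springer, New York, 1976.
\bibitem[Ho]{ho} Hong, J., {\it Realization in $\R^3$ of complete Riemannian manifolds with negative curvature}, Comm. Anal. Geom. {\bf 1} (1993), 487--514.
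\bibitem[Hu]{hu} Huber, A., {\it On subharmonic functions and differential geometry in the large}, Comment. Math. Helv. {\bf 32} (1957), 13--72.
\bibitem[KO]{ko} Klotz, T., Osserman, R., {\it Complete surfaces in $E^3$ with constant mean curvature}, Comment. Math. Helv. {\bf 41} (1966/67), 313--318.
\bibitem[Me]{me} Mendon\c ca, S., {\it Complete negatively curved immersed ends in $\R^3$}, arXiv:1405.1280.
\bibitem[Mi]{mi} Milnor, T. K., {\it Efimov's theorem about complete immersed surfaces of negative curvature}, Adv. Math. {\bf 8} (1972), 474--543.
\bibitem[Na]{na} Nash, J., {\it $C^1$ isometric imbeddings}, Ann. of Math. {\bf 60} (1954), 383--396.
\bibitem[SST]{sst} Shiohama, K., Shioya, T., Tanaka, M., {\it The Geometry of Total Curvature on Complete Open Surfaces}, Cambridge University Press, 2003.
\bibitem[Wh]{wh} Whitney, H., {\it Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. {\bf 36} (1934), 63--89.
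\end{thebibliography}

\end{document}
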